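\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{A polynomial-time algorithm for planted clusters\\ in arbitrary Gaussian location mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study clustering of points in $\R^d$ that are observed with standard Gaussian error. A planted cluster is a ball of radius $R$ holding a fraction $\alpha$ of the true locations. The other locations, possibly the vast majority, are `noise' points placed by an adversary. We give an algorithm that runs in time polynomial in $d$ and $1/\alpha$ and lists the center of every planted cluster to within $O(R+\sqrt{\log(2/\alpha)})$. Earlier polynomial-time methods have error $\alpha^{-\Omega(1)}$. Known statistical query lower bounds force that larger error as soon as the noise points carry slightly less Gaussian error than the clusters.

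The method also shows that no class of Gaussian location mixtures defined by a support constraint has a superpolynomial gap between samples and time. Let $\Theta\subseteq\R^d$ be any Borel set, and suppose that some estimator learns all mixtures with means in $\Theta$ to constant accuracy from $n$ samples. Then our algorithm, without being told $\Theta$, learns them to accuracy $\eps$ and denoises within $\eps$ of the Bayes risk in time $\poly(n,d,1/\eps)$. For continuous mixtures, the best earlier running time we know of is quasi-polynomial.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Clustering is intractable in the worst case, so one looks for broad families of inputs in which hidden clusters can be found efficiently. Ames and Vavasis \cite{AV} gave such a family for graphs. Their inputs contain $k$ planted cliques, together with noise edges and with noise nodes that belong to no clique. They closed by asking whether a similar theory exists when clustering is defined by a distance function.

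In this paper we treat the standard distance-based model and allow unrestricted noise points. Each data point has the form
\begin{equation}\label{model}
X=\theta+g,\qquad \theta\sim\nu,\qquad g\sim N(0,I_d),
\end{equation}
where the location $\theta$ and the error $g$ are independent. The distribution $\nu$ is unknown and \emph{arbitrary}. An \emph{$(R,\alpha)$-cluster} is a closed ball of radius $R$ with $\nu$-mass at least $\alpha$. The error has length about $\sqrt d$, which may far exceed the distances between clusters, so the clusters cannot be read off from pairwise distances.

In Section~\ref{sec:problem} we assume that rough cluster centers are given. We construct a probability density that accounts for all the data originating near those centers, whatever the rest of $\nu$ may be. We then apply this construction in two cases. In the first, presented in Section~\ref{sec:adv}, an adversary places all locations outside the clusters. We find every $(R,\alpha)$-cluster to within $O(R+\sqrt{\log(2/\alpha)})$ in time $\poly(d,1/\alpha)$, with no initial centers. As a consequence, planted clusters among $N$ points are told apart exactly at separation $O(R+\sqrt{\log N})$. In Section~\ref{sec:random} the locations are drawn from a prior concentrated on $k$ unknown balls of radius $R$. We learn the law of $X$ and a nearly Bayes-optimal denoiser in time $\poly(d,k,e^{R^2},1/\eps)$. We then show that this covers every support constraint under which learning is statistically possible.

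The reason for working with \eqref{model} is that data seldom consist of a few exactly repeated locations. Clusters have extent, and they sit among small groups, isolated points and diffuse background. It is therefore natural to ask for a running time that depends only on the cluster being sought.

Our results are related to three lines of work. The first concerns mixtures of $k$ Gaussians, where $\nu$ has $k$ atoms. Chen and Yang \cite{CY} found the exact recovery threshold of a semidefinite relaxation for $k=O(\log N/\log\log N)$. Regev and Vijayaraghavan \cite{RV} identified $\sqrt{\log k}$ as the separation at which polynomially many samples determine the means. Liu and Li \cite{LL} reached separation $(\log k)^{1/2+c}$ in polynomial time. Diakonikolas and Kane gave quasi-polynomial density estimation \cite{DK20}, and later polynomial-time density estimation when the $k$ means lie in one ball of radius $O(\sqrt{\log k})$ \cite{DK24}. See \cite{DD,HC} for recent work on boundedly placed means. The methods of \cite{LL,DK24} are the closest to ours. They repeatedly project onto the range of a moment matrix of rank at most $k$, and under \eqref{model} there is no such rank bound. Approximating $\nu$ by $k$ atoms does not remove the difficulty, since the approximation error can be visible in a sample of size $\poly(k)$.

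The second line concerns outliers. If a fraction $1-\alpha$ of the \emph{observations} is arbitrary, the task is list-decodable mean estimation \cite{CSV}. For Gaussian clusters, polynomial-time algorithms have error $\alpha^{-\Omega(1)}$, and polylogarithmic error takes quasi-polynomial time \cite{DKS,KSS}. Diakonikolas, Kane and Stewart \cite{DKS} showed that a trade-off of this kind is necessary for statistical query algorithms. Outliers of the form \eqref{model} are known as mean-shift contamination. They are handled efficiently in \cite{DIKP} when one atom carries a majority of the mass. We know of no earlier improvement on the list-decoding bounds for small $\alpha$.

The third line concerns continuous mixing distributions. Saha and Guntuboyina \cite{SG} analyzed nonparametric maximum likelihood for density estimation and denoising, but that estimator is not known to be computable in high dimension. Gatmiry, Kelner and Lee \cite{GKL} used diffusion models to learn mixtures supported on $k$ balls of constant radius. Their algorithm takes quasi-polynomial time and assumes a minimum weight. Theorem~\ref{thm:cover} takes polynomial time, needs no minimum weight, and tolerates noise points.

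Several of our tools are borrowed. Iterated projection comes from \cite{LL,DK24}. We run it one coordinate at a time, as in the tensor-train decomposition \cite{Ose}. Maintaining a list of candidates while coordinates are added also appears in \cite{BBK}. Splitting a Gaussian observation into independent copies is standard \cite{LDWR}, as is the general idea of filtering outliers \cite{DKS}. Our likelihood argument follows Lindsay's optimality condition for mixtures \cite{Lin}, with a semidefinite parametrization in the spirit of \cite{MBR}.

The main new step replaces the rank bound by a trace bound. We split each observation into four copies, use two to estimate a positive semidefinite moment matrix, and use the other two to decide whether the observation is kept. A location can inflate the trace through an event so rare that a direct test would almost never see it. Reverse hypercontractivity shows that repeated perturbations of a single test copy detect such an event nonetheless. The filtered matrix therefore has few large eigenvalues for every $\nu$.

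\section{The Planted Cluster Problem}
\label{sec:problem}

Let $\gamma$ be the standard Gaussian density and let $\gamma_c(x)=\gamma(x-c)$. The data have density $P=\nu*\gamma$. We write $\Ball(c,R)$ for a closed ball, $\|\cdot\|$ for the Euclidean or spectral norm, and $\|\cdot\|_p$ for the norm of $L^p(\gamma)$. A \emph{subpopulation} is a measure $\nu_0$ with $0\le\nu_0\le\nu$, and $|\nu_0|$ is its total mass.

Algorithms draw independent samples from $P$. Running time counts real arithmetic operations, with elementary functions, symmetric eigendecomposition, and uniform and Gaussian random numbers available exactly. Rejection sampling is charged its expected time. Every other loop is cut off at the bound proved for it. All polynomials have absolute constant degree.

Since $\nu_0*\gamma\le P$, the true density satisfies $\int(\nu_0*\gamma)^2/P\le|\nu_0|$ for every subpopulation. In general $P$ cannot be learned from polynomially many samples. The following theorem gives a computable density that satisfies nearly the same inequality for all subpopulations near a given list.

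\begin{theorem}\label{thm:local}
Let $\nu$ be any probability measure on $\R^d$. Let a list $\List$ of $\ell$ points, a radius $R$ and $\eps\in(0,1)$ be given, and put $q_0=\ell^{-1}\sum_{c\in\List}\gamma_c$. In time $\poly(d,\ell,e^{R^2},1/\eps)$ one can compute a probability density $q\propto hq_0$ such that, with probability at least $1-\eps$,
\begin{equation}\label{dominate}
\int\frac{(\nu_0*\gamma)^2}{q}\le|\nu_0|+\eps
\end{equation}
for every subpopulation $\nu_0$ supported on $\bigcup_{c\in\List}\Ball(c,R)$. The function $h$ can be evaluated in polynomial time, and $h$ and $1/h$ have known polynomial upper bounds.
\end{theorem}

The last property allows us to sample from $q$ by rejection from $q_0$. We prove the theorem in the next three subsections, writing $G=e^{R^2}$ throughout.

\subsection{Results on Gaussian space}

Let $\psi_a(x)=\gamma_a(x)/\gamma(x)=\exp(a^Tx-\|a\|^2/2)$. This function is a product over coordinates, and $\|\psi_a\|_p=e^{(p-1)\|a\|^2/2}$. Let $H_0,H_1,\dots$ be the orthonormal univariate Hermite polynomials. For $f\in L^2(\gamma)$, let $f^{=t}$ and $f^{>t}$ be the parts of its Hermite expansion of total degree equal to $t$ and greater than $t$. The Hermite generating function gives
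\begin{equation}\label{hermite}
\|\psi_a^{=t}\|_2^2=\|a\|^{2t}/t!,\qquad \psi_{4a}^{=t}=4^t\psi_a^{=t}.
\end{equation}
Since $\sum_{t>m}\|a\|^{2t}/t!\le2^{-m}e^{2\|a\|^2}$, it follows that
\begin{equation}\label{tail}
\|\psi_a^{>m}\|_2\le 2^{-m/2}G\qquad\text{if }\|a\|\le R.
\end{equation}

We also need one case of Borell's reverse hypercontractive inequality \cite{Bor}; see \cite{MORSS} for the two-function form.

\begin{theorem}[Borell]\label{thm:borell}
Let $g,g''$ be independent standard Gaussian vectors of any dimension, and let $g'=\frac12g+\frac{\sqrt3}{2}g''$. For nonnegative measurable functions $u$ and $v$,
\[
\E[u(g)v(g')]\ge\big(\E\sqrt{u(g)}\big)^2\big(\E\sqrt{v(g')}\big)^2.
\]
In particular, if $u$ and $v$ take values in $[0,1]$, then $\E[u(g)v(g')]\ge(\E u(g)\,\E v(g'))^2$.
\end{theorem}

\subsection{Construction of the auxiliary features}

We seek a space of polynomial dimension that nearly contains $(\nu_0*\gamma)/\gamma=\int\psi_\theta\,d\nu_0$ for all subpopulations in $\Ball(0,R)$. We add one coordinate at a time, which multiplies the dimension by a factor $m+1$. The next lemma takes this factor back.

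\begin{lemma}\label{lem:compress}
Let $m\ge1$ and $\zeta\in(0,1)$. There is an integer $D\ge m+1$, of size $\poly(m,G,1/\zeta)$, with the following property. Let $\phi$ be a vector of at most $D$ orthonormal functions in $L^2(\gamma)$, and put $b(\theta)=\int\phi\,\psi_{\theta/4}\,\gamma$. Using $\poly(d,D)$ operations and evaluations of $\phi$, one can compute an orthogonal projection matrix $Q$, with null space of dimension at most $D/(m+1)$, such that with probability at least $1-\zeta$,
\begin{equation}\label{compress}
\int_{\Ball(0,R)}Q\,b(\theta)b(\theta)^TQ\,d\nu(\theta)\preceq\zeta^2I.
\end{equation}
\end{lemma}

\begin{proof}
Define, in this order,
\[
B=\Big(\frac{2G}{\zeta}\Big)^4,\quad \omega=\frac{\zeta^2}{24},\quad
T=\Big\lceil\frac{2B(m+1)}{\omega}\Big\rceil^2,\quad
D=\Big\lceil\frac{4GT(m+1)}{\omega}\Big\rceil^2,\quad \kappa=2GT\sqrt D.
\]

\emph{Truncation.} Let $\tilde\phi(y)=\phi(y)$ if $\|\phi(y)\|^2\le BD$, and let $\tilde\phi(y)=0$ otherwise. Put $\tilde b(\theta)=\int\tilde\phi\,\psi_{\theta/4}\,\gamma$. The truncated set $J$ has Gaussian measure at most $1/B$. By the inequalities of Bessel and H\"older,
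\begin{equation}\label{trunc}
\|b(\theta)-\tilde b(\theta)\|\le\|\psi_{\theta/4}1_J\|_2\le GB^{-1/4}=\zeta/2\qquad\text{if }\|\theta\|\le R.
\end{equation}

\emph{Splitting.} Let $O$ be a $4\times4$ matrix of signs with orthogonal rows and first column all ones. Given a sample $X$, draw standard Gaussian vectors $g_2,g_3,g_4$ and set $Z_i=X+\sum_{j=2}^4O_{ij}g_j$. Given $\theta$, the vectors $Z_1,\dots,Z_4$ are independent with law $N(\theta,4I)$. A \emph{blur} of a vector $z$ is $(z+\sqrt{12}\,g'')/4$, where $g''$ is a fresh standard Gaussian vector. Given $\theta$, a blur of $Z_i$ has law $N(\theta/4,I)$ and has correlation $1/2$ with $Z_i$ in each coordinate.

\emph{The filter.} Let
\[
\mathcal E=\{(y,y'):\tilde\phi(y)^T\tilde\phi(y')>\kappa\}.
\]
Blur the pair $(Z_3,Z_4)$ independently $T$ times, and \emph{accept} the sample if none of the $T$ results lies in $\mathcal E$. Conditionally on $\theta$, let $A(\theta)$ be the probability of acceptance, and let $\pi(\theta)$ be the probability that one blurred pair lies in $\mathcal E$.

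By orthonormality, $\phi(y)^T\phi(y')$ has second moment at most $D$ under $\gamma\otimes\gamma$. Hence $\mathcal E$ has Gaussian measure at most $D/\kappa^2$. If $\|\theta\|\le R$, the Cauchy--Schwarz inequality gives $\pi(\theta)\le\|\psi_{\theta/4}\|_2^2\sqrt D/\kappa\le1/(2T)$. By the union bound,
\begin{equation}\label{accept}
A(\theta)\ge1/2\qquad\text{if }\|\theta\|\le R.
\end{equation}

Now let $\theta$ be arbitrary. Let $F=F(Z_3,Z_4)$ be the probability, given $(Z_3,Z_4)$, that a blur of this pair lies in $\mathcal E$. Then $A(\theta)=\E[(1-F)^T\mid\theta]$. Apply Theorem~\ref{thm:borell}, after centering and scaling, to the functions $(1-F)^T$ and $1_{\mathcal E}$. We obtain
\begin{equation}\label{key}
\big(A(\theta)\pi(\theta)\big)^2\le\E[(1-F)^TF\mid\theta]\le 1/T\qquad\text{for every }\theta\in\R^d.
\end{equation}

\emph{The moment matrix.} Let $Y$ and $Y'$ be blurs of $Z_1$ and $Z_2$. Given $\theta$, they are independent of each other and of acceptance. Therefore
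\[
M:=\E\big[1_{\rm accept}\,\tilde\phi(Y)\tilde\phi(Y')^T\big]=\int A(\theta)\,\tilde b(\theta)\tilde b(\theta)^T\,d\nu(\theta)\succeq0.
\]
Moreover $\|\tilde b(\theta)\|^2=\E[\tilde\phi(Y)^T\tilde\phi(Y')\mid\theta]\le\kappa+BD\,\pi(\theta)$. By \eqref{key} and the choice of $T$ and $D$,
\begin{equation}\label{trace}
\tr M\le2GT\sqrt D+\frac{BD}{\sqrt T}\le\frac{\omega D}{m+1}.
\end{equation}

The random matrix that defines $M$ has Frobenius norm at most $BD$. Let $\hat M$ be the symmetrized average of $\lceil(BD/\omega)^2/\zeta\rceil$ independent copies. By Chebyshev's inequality, $\|\hat M-M\|\le\omega$ with probability at least $1-\zeta$. Let $Q$ project onto the eigenvectors of $\hat M$ with eigenvalue at most $2\omega$. If its null space is too large, output $Q=I$ instead.

Suppose $\|\hat M-M\|\le\omega$. By Weyl's inequality, the number of eigenvalues of $\hat M$ above $2\omega$ is at most the number of eigenvalues of $M$ above $\omega$. By \eqref{trace}, this is at most $D/(m+1)$. For a unit vector $u$ in the range of $Q$, \eqref{accept} gives
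\[
\int_{\Ball(0,R)}(u^T\tilde b)^2\,d\nu\le2u^TMu\le6\omega=\zeta^2/4.
\]
Together with \eqref{trunc} and the triangle inequality in $L^2(\nu)$, this proves \eqref{compress}.
\end{proof}

\begin{lemma}\label{lem:features}
Let $\xi\in(0,1)$. There is a number $K=\poly(d,G,1/\xi)$, with $K\ge1$, such that in time $\poly(d,G,1/\xi)$ one can construct a vector-valued function $\Phi$ with the following properties. It can be evaluated in polynomial time, and $\|\Phi(x)\|\le K$ for all $x$. With probability at least $1-\xi$, for every subpopulation $\nu_0$ supported on $\Ball(0,R)$ there is a vector $v$ with
\[
\|v\|\le G,\qquad\big\|v^T\Phi-(\nu_0*\gamma)/\gamma\big\|_2\le\xi.
\]
\end{lemma}

\begin{proof}
Let $m_0$ be the least integer with $2^{-m_0/2}G\le\xi/3$, so that $4^{m_0}=\poly(G,1/\xi)$. Put $\zeta=4^{-m_0}\xi/(6dG)$, and let $m$ be the least integer with $2^{-m/2}\le\zeta$. Take $D$ from Lemma~\ref{lem:compress}.

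We construct spaces $U_j$ of polynomials in $x_1,\dots,x_j$, each of dimension at most $D/(m+1)$. Let $U_0$ be the constants. Given $U_{j-1}$ with an orthonormal basis, set
\[
\tilde U_j=U_{j-1}\otimes\mathrm{span}\{H_0(x_j),\dots,H_m(x_j)\}.
\]
Apply Lemma~\ref{lem:compress} to the product basis of $\tilde U_j$, using the first $j$ coordinates of fresh samples. Let $U_j\subseteq\tilde U_j$ correspond to the null space of the resulting matrix $Q$. All $d$ applications succeed with probability at least $1-d\zeta\ge1-\xi$, and we assume that they do.

Let $\Pi_j$ and $\tilde\Pi_j$ be the orthogonal projections of $L^2(\gamma)$ onto $U_j\otimes L^2$ and $\tilde U_j\otimes L^2$, where the second factor refers to the last $d-j$ variables. Their ranges are nested, and $\Pi_0=I$. Fix $\nu_0$ and let $f=\int\psi_{\theta/4}\,d\nu_0$. The range of $\Pi_{j-1}-\tilde\Pi_j$ involves only Hermite polynomials of total degree above $m$. Hence, by \eqref{tail},
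\begin{equation}\label{step1}
\|(\Pi_{j-1}-\tilde\Pi_j)f\|_2\le\zeta G.
\end{equation}

Next write $\theta=(\theta',\theta'')$ with $\theta'\in\R^j$. In the basis of $\tilde U_j$,
\[
(\tilde\Pi_j-\Pi_j)f=\int Qb(\theta')\otimes\psi_{\theta''/4}\,d\nu_0(\theta).
\]
By \eqref{compress}, the linear map $u\mapsto\int Qb(\theta')u(\theta)\,d\nu_0$ has norm at most $\zeta$ on $L^2(\nu_0)$. Apply this map to each Hermite coefficient of $\psi_{\theta''/4}$, regarded as a function of $\theta$, and sum the squared norms. This gives
\begin{equation}\label{step2}
\|(\tilde\Pi_j-\Pi_j)f\|_2^2\le\zeta^2\int\|\psi_{\theta''/4}\|_2^2\,d\nu_0\le\zeta^2G^2.
\end{equation}
Adding the bounds \eqref{step1} and \eqref{step2} over $j$ yields $\|f-\Pi_df\|_2\le2d\zeta G=4^{-m_0}\xi/3$. Let $\phi$ be the orthonormal basis of $U_d$, and write $\Pi_df=v^T\phi$. Then $\|v\|\le\|f\|_2\le G$.

It remains to undo the factor $1/4$. Define $\Gamma u=\sum_{t\le m_0}4^tu^{=t}$, an operator of norm $4^{m_0}$. By \eqref{hermite}, $\Gamma f$ is the part of $s=\int\psi_\theta\,d\nu_0$ of degree at most $m_0$. Put $\Psi=\Gamma\phi$, entry by entry. By \eqref{tail},
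\[
\|v^T\Psi-s\|_2\le4^{m_0}\|\Pi_df-f\|_2+\|s^{>m_0}\|_2\le2\xi/3.
\]
Let $K=4^{m_0}D(3G^2/\xi)^2$. Set $\Phi=\Psi$ where $\|\Psi\|\le K$, and $\Phi=0$ elsewhere. Since $\int\|\Psi\|^2\gamma\le16^{m_0}D$, the truncated set has Gaussian measure at most $(\xi/(3G^2))^4$. Since $\|s\|_4\le G^2$, truncation adds at most $\xi/3$ to the error.

Finally, we explain the evaluation. The basis of $U_j$ at a point $x$ is a stored matrix times the Kronecker product of the basis of $U_{j-1}$ at $x$ with $(H_t(x_j))_{t\le m}$. Run this recursion with $z^tH_t(x_j)$ in place of $H_t(x_j)$, where $z$ is a formal variable. Discard powers of $z$ above $m_0$, and set $z=4$ at the end. The result is $\Psi(x)$.
\end{proof}

\subsection{Definition of the density and optimality conditions}

Fitting the features by least squares would let the noise points distort the fit. We use a likelihood instead, and deduce \eqref{dominate} from its first-order optimality conditions.

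\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $\beta=\eps/20$ and $\xi=\beta^2\ell^{-3/2}$. For each $c\in\List$, apply Lemma~\ref{lem:features} to the samples $X-c$, obtaining $\Phi_c$. All these applications succeed with probability at least $1-\eps/2$. Stack the features into
\[
\varphi(x)=\Big(\frac{\gamma_c(x)\Phi_c(x-c)}{K\ell\,q_0(x)}\Big)_{c\in\List},\qquad\text{so that }\|\varphi(x)\|\le1.
\]
Let $\lambda=\beta^4/(4K^2\ell^3G^2)$. For a matrix $W\succeq0$ define
\[
h_W=\sqrt{\beta^2+\varphi^TW\varphi},\qquad
\mathcal F(W)=\E_P\log h_W-\E_{q_0}h_W-\lambda\,\tr W.
\]
The gradient of $\mathcal F$ is
\[
S(W)=\tfrac12\E_P\frac{\varphi\varphi^T}{h_W^2}-\tfrac12\E_{q_0}\frac{\varphi\varphi^T}{h_W}-\lambda I.
\]
We do not need to maximize $\mathcal F$, which need not be concave. It suffices to satisfy the approximate Karush--Kuhn--Tucker conditions
\begin{equation}\label{kkt}
S(W)\preceq\lambda I,\qquad\langle S(W),W\rangle\ge-\beta,
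\end{equation}
where $\langle\cdot,\cdot\rangle$ is the trace inner product.

\emph{Finding $W$.} Start at $W=0$. In each round, use fresh samples to compute a symmetric $\hat S$ with $\|\hat S-S(W)\|\le\lambda/(4+4\,\tr W)$. Then do the following.
\begin{enumerate}
\item If $\hat S$ has a unit eigenvector $u$ with eigenvalue above $3\lambda/4$, add $\Delta=\frac12\lambda\beta^4uu^T$ to $W$.
\item Otherwise, if $\langle\hat S,W\rangle<-3\beta/4$, add $\Delta=-\frac12\beta W$ to $W$.
\item Otherwise stop. Since $\lambda\le\beta$, the conditions \eqref{kkt} hold.
\end{enumerate}
The square root is concave, and $\log(1+x)\ge x-x^2$ for $x\ge-1/2$. Hence both updates satisfy
\[
\mathcal F(W+\Delta)\ge\mathcal F(W)+\langle S(W),\Delta\rangle-\tfrac12\sup_x\big(\varphi^T\Delta\varphi/h_W^2\big)^2.
\]
In the first update $u^TS(W)u\ge\lambda/2$, and the gain is at least $\lambda^2\beta^4/8$. In the second $\langle S(W),W\rangle\le-\beta/2$, and the gain is at least $\beta^2/8$. On the other hand,
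\[
\mathcal F(0)=\log\beta-\beta,\qquad \mathcal F(W)\le\log(1+\tr W)-\lambda\,\tr W\le\log(1/\lambda).
\]
So the number of rounds is polynomial, and so is $\tr W$. The matrices averaged in $S(W)$ have Frobenius norm at most $\beta^{-2}$. Thus polynomially many samples make all the estimates accurate with probability at least $1-\eps/2$.

Let $h=h_W$ for the final $W$, so that $\beta\le h\le\sqrt{1+\tr W}$. Output $q=hq_0/\bar h$, where $\bar h=\E_{q_0}h$.

\emph{Verification of \eqref{dominate}.} Since $\varphi^TW\varphi=h^2-\beta^2$, the second condition in \eqref{kkt} gives $\E_{q_0}[h-\beta^2/h]\le1+2\beta$. Hence $\bar h\le1+3\beta$.

Let $\nu_0$ be as in the theorem, and write $w=|\nu_0|$, $p=\nu_0*\gamma$ and $s=p/q_0$. Split $\nu_0$ into $\ell$ subpopulations, one in each ball, and approximate each by Lemma~\ref{lem:features}. Since $\gamma_c\le\ell q_0$, each approximation contributes an error of at most $\sqrt\ell\,\xi$ in $L^2(q_0)$. We obtain $f=v^T\varphi$ with
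\[
\|v\|^2\le K^2\ell^3G^2,\qquad\|s-f\|_{L^2(q_0)}\le\beta^2.
\]
Let $\langle\cdot,\cdot\rangle_*$ and $\|\cdot\|_*$ refer to $L^2(q_0/h)$, and put $y=\|f\|_*$. Since $h\ge\beta$, we have $\|s-f\|_*\le\beta$. The first condition in \eqref{kkt}, applied to $v$, gives
\[
\E_P[f^2/h^2]\le y^2+4\lambda\|v\|^2\le y^2+\beta^4.
\]
By the Cauchy--Schwarz inequality and $p\le P$,
\[
y^2-\beta y\le\langle s,f\rangle_*=\int p\,\frac fh\le\sqrt w\,\big(\E_P[f^2/h^2]\big)^{1/2}\le\sqrt w\,y+\beta^2.
\]
It follows that $y\le\sqrt w+2\beta$, and so $\|s\|_*\le\sqrt w+3\beta$. Therefore
\[
\int\frac{p^2}{q}=\bar h\,\|s\|_*^2\le(1+3\beta)(\sqrt w+3\beta)^2\le w+\eps.\qedhere
\]
\end{proof}

\section{The Adversarial Case}
\label{sec:adv}

Suppose now that an adversary chooses $\nu$ and that no centers are known. The main theorem for this case places no condition on $\nu$.

\begin{theorem}\label{thm:adv}
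Let $\nu$ be any probability measure on $\R^d$, and let $R\ge0$, $\alpha\in(0,1]$ and $\delta\in(0,1)$ be given. In time $\poly(d,1/\alpha,1/\delta)$ one can compute a list of
\[
\Big\lceil\frac2\alpha\log\frac6{\alpha\delta}\Big\rceil
\]
points such that, with probability at least $1-\delta$, the center of every $(R,\alpha)$-cluster is within $10\max\{R,\sqrt{\log(2/\alpha)}\}$ of the list.
\end{theorem}

The theorem also applies to a fixed configuration. Let an adversary choose $\theta_1,\dots,\theta_N\in\R^d$, and let the data be $X_i=\theta_i+g_i$, with independent standard Gaussian errors drawn afterwards. Suppose the indices are partitioned into planted clusters $C_1,\dots,C_k$ and a set $C_{k+1}$ of noise points.

\begin{cor}\label{cor:planted}
There is an absolute constant $C$ with the following property. Let $R$ and $\alpha$ be given, let $N\ge(2d/\alpha)^C$, and assume the following.
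\begin{enumerate}
\item For each $s\le k$, the set $C_s$ has at least $\alpha N$ members, and their locations lie in $\Ball(\mu_s,R)$.
\item For $s\ne s'$, we have $\|\mu_s-\mu_{s'}\|>60(R+\sqrt{\log N})$.
\end{enumerate}
Then in time $\poly(N)$ one can compute a graph on the data points such that, with probability $1-O(N^{-1/C})$, its restriction to $C_1\cup\dots\cup C_k$ is exactly the disjoint union of the cliques on $C_1,\dots,C_k$.
\end{cor}

We make three remarks on these statements. First, a list of about $1/\alpha$ points is necessary, because there may be that many clusters. Nothing can be promised about the edges at noise points, since these points may be placed inside the planted clusters. Second, separation of order $\sqrt{\log N}$ is necessary for exact recovery even without noise points \cite{CY}.

Third, the assumption that noise points carry the full Gaussian error appears to be exactly what makes the problem tractable. Larger variance is harmless, since the excess can be absorbed into $\nu$. Suppose instead that noise points carry variance $\sigma^2$ for a constant $\sigma<1$. Take a sample $Z$ from $\alpha N(\mu,I)+(1-\alpha)P'$, with $P'$ arbitrary, and form $\sqrt{1-\sigma^2}\,Z+\sigma g$. The result has a unit-variance cluster at $\sqrt{1-\sigma^2}\,\mu$ and noise points of variance $\sigma^2$. So for every fixed $\sigma<1$ the problem contains general list-decodable mean estimation, up to a constant factor in the error. The statistical query lower bound of \cite{DKS} then applies.

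For the proofs we first show how to extract locations from a density satisfying \eqref{dominate}. Let $q\propto hq_0$ be as in Theorem~\ref{thm:local}, let $\tau\in(0,1]$, and let $n\ge1$. Given a point $X$, the \emph{decoder} draws $t$ uniformly from $[\tau,2\tau]$ and sets $Y=X+\sqrt t\,g'$, with $g'$ standard Gaussian. It then draws $n$ independent points from the density proportional to $q(x)e^{-\|x-Y\|^2/(2t)}$, takes their average $\bar x$, and returns
\[
\hat\theta=Y+\frac{1+t}{t}(\bar x-Y).
\]
With $q_0$ in place of $q$, the density to be sampled is an explicit Gaussian mixture. Hence each draw takes polynomial expected time by rejection.

\begin{lemma}\label{lem:decode}
Let $\rho$ be a probability measure with bounded support, let $p=\rho*\gamma$, and suppose that $\int p^2/q\le\Lambda$. If $X=\theta+g$ with $\theta\sim\rho$, then
\[
\E\big\|\hat\theta-\E[\theta\mid t,Y]\big\|^2\le\frac{18\log\Lambda}{\tau}+\frac{16\,d\sqrt\Lambda}{\tau n}.
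\]
\end{lemma}

\begin{proof}
Let $p_t$ and $q_t$ be the convolutions of $p$ and $q$ with $N(0,tI)$. By the data processing inequality, $\int p_t^2/q_t\le\Lambda$. By Jensen's inequality, $0\le\int p_t\log(p_t/q_t)\le\log\Lambda$. Differentiation under the integral gives Tweedie's formulas \cite{Efr}:
\[
\E[\theta\mid t,Y]=Y+(1+t)\nabla\log p_t(Y),\qquad\E[\bar x\mid t,Y]=Y+t\nabla\log q_t(Y).
\]
So, given $(t,Y)$, the vector to be bounded has mean $(1+t)(\nabla\log q_t-\nabla\log p_t)(Y)$.

Both $p_t$ and $q_t$ solve the heat equation. Integration by parts yields the relative de Bruijn identity (see \cite{Ver}):
\[
\frac{d}{dt}\int p_t\log\frac{p_t}{q_t}=-\frac12\int p_t\,\|\nabla\log p_t-\nabla\log q_t\|^2.
\]
There are no boundary terms, because the densities have Gaussian tails and their logarithmic derivatives grow at most polynomially. Integrate over $[\tau,2\tau]$ and use $(1+t)^2\le9$. The squared conditional mean has expectation at most $18\tau^{-1}\log\Lambda$.

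The conditional variance is at most $9V_t(Y)/(t^2n)$, where $V_t(y)$ is the mean of $\|x-y\|^2$ for one draw $x$. If $y$ had density $q_t$, then $x-y$ would have law $N(0,tI)$. Hence $\int V_t^2q_t\le t^2\E\|g\|^4\le3t^2d^2$. The Cauchy--Schwarz inequality gives $\int V_tp_t\le\sqrt{3\Lambda}\,td$, and the lemma follows since $9\sqrt3<16$.
\end{proof}

The accuracy in Lemma~\ref{lem:decode} does not depend on how rough the initial centers were. We can therefore add one coordinate at a time and restore the accuracy after each addition.

\begin{proof}[Proof of Theorem~\ref{thm:adv}]
Put $L=\sqrt{\log(2/\alpha)}$. If $R>L$, let $\sigma=R/L$, add independent $N(0,(\sigma^2-1)I)$ noise to each sample, and divide by $\sigma$. This is again an instance of \eqref{model}, with clusters of radius $L$. It therefore suffices to achieve error $10L$ when $R\le L$.

Fix a maximal family of pairwise disjoint $(R,\alpha)$-clusters $\Ball(\mu_s,R)$. It has at most $1/\alpha$ members. Every other cluster meets one of them, so its center is within $2R$ of some $\mu_s$. Put
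\[
\delta_j=\frac{\delta}{2(d+1-j)^2},\qquad\ell_j=\Big\lceil\frac2\alpha\log\frac3{\alpha\delta_j}\Big\rceil.
\]
We construct lists $\List_j\subset\R^j$ of $\ell_j$ points such that the projection of each $\mu_s$ to the first $j$ coordinates is within $R+7L$ of $\List_j$. Stage $j$ will fail with probability at most $\delta_j$. Since $\sum_j\delta_j\le\delta$ and $3R+7L\le10L$, the list $\List_d$ then proves the theorem.

Let $\List_0$ consist of the empty vector, and suppose that $\List_{j-1}$ is available. Take the $j$th coordinates of $\ell_j$ fresh samples. For each $s$, each of these numbers is within $R+1$ of the $j$th coordinate of $\mu_s$ with probability at least $\alpha/2$. So every $s$ has such a number, except with probability $\alpha^{-1}e^{-\alpha\ell_j/2}\le\delta_j/3$. Append each number to each member of $\List_{j-1}$. Every projected ball of the family then lies within $3R+7L+1\le12L$ of one point of the resulting list.

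Apply Theorem~\ref{thm:local} in $\R^j$ to this list, with radius $12L$ and $\eps=\alpha\delta_j/3$. The time is polynomial because $e^{L^2}=2/\alpha$. Fix $s$, let $w\ge\alpha$ be the mass of $\Ball(\mu_s,R)$, and let $\rho$ be the projection of $\nu$ conditioned on that ball. Then $w\rho$ is a subpopulation of the projected model, and \eqref{dominate} gives
\[
\int\frac{(\rho*\gamma)^2}{q}\le\frac{w+\alpha}{w^2}\le\frac2\alpha.
\]

Let $\List_j$ consist of the outputs of the decoder on $\ell_j$ fresh projected samples, with $\tau=1$ and $n=\lceil16d\sqrt{2/\alpha}\rceil$. Condition on a sample having its location in $\Ball(\mu_s,R)$. The bound of Lemma~\ref{lem:decode} is then at most $18L^2+1\le20L^2$, and $\E[\theta\mid t,Y]$ lies in the projected ball. By Markov's inequality, the output is within $R+7L$ of the projected center with conditional probability at least $1/2$. As before, every $s$ is served except with probability $\delta_j/3$. The three failure probabilities sum to at most $\delta_j$.
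\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planted}]
Let $\nu$ be the empirical distribution of the locations. Run Theorem~\ref{thm:adv} twice with $\delta=N^{-1/C}$, supplying data points chosen uniformly with replacement. For $C$ large, each run uses at most $N^{1/4}$ points and returns at most $N$ points. Except with probability $O(N^{-1/2})$, no index is chosen twice. On that event the inputs agree with independent samples from $\nu*\gamma$, under the coupling that gives a fresh error to each repeated index.

For each $i$, use the list from a run that did not see $X_i$, and let $c_i$ be its point nearest to $X_i$. Let $c^*$ be its point nearest to $\theta_i$, and put $r=\sqrt{6\log N}$. The list is independent of $g_i$. So, except with probability $1/N$, we have $g_i^T(c-c^*)\le r\|c-c^*\|$ for all $i$ and all points $c$ of the list used for $i$. Expanding $\|X_i-c_i\|^2\le\|X_i-c^*\|^2$ gives
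\[
\|\theta_i-c_i\|^2-\|\theta_i-c^*\|^2\le2r\big(\|\theta_i-c_i\|+\|\theta_i-c^*\|\big).
\]
Thus $\|\theta_i-c_i\|\le\|\theta_i-c^*\|+2r$. For $i\in C_s$, Theorem~\ref{thm:adv} now gives $\|c_i-\mu_s\|\le15(R+\sqrt{\log N})$. Join $i$ and $j$ when $\|c_i-c_j\|\le30(R+\sqrt{\log N})$. By the separation assumption, two planted points are joined exactly when they lie in the same cluster.
\end{proof}

\section{The Randomized Case}
\label{sec:random}

We now regard $\nu$ as an unknown prior from which the locations are drawn at random. Its clusters may overlap and need not be discrete. The goals are to learn $P$ and to estimate $\theta$ from $X$ as well as one could with knowledge of $\nu$. Write $\TV$ for total variation distance and $\mmse(\nu)=\E\|\theta-\E[\theta\mid X]\|^2$ for the Bayes risk.

\begin{theorem}\label{thm:cover}
Suppose that $k$ unknown balls of radius $R$ carry all but a fraction $\eta$ of $\nu$. Given $k$, $R$ and $\eps\in(0,1)$, one can compute in time $\poly(d,k,e^{R^2},1/\eps)$ a density $q$ and a randomized estimator $\tilde\theta$ such that the following hold with probability at least $1-\eps$.
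\begin{enumerate}
\item $\TV(P,q)\le\sqrt\eta+\eps$.
\item If $\eta=0$, then $\E\|\tilde\theta(X)-\theta\|^2\le\mmse(\nu)+\eps$ for a fresh sample $X=\theta+g$.
\end{enumerate}
Within the same time bound one can sample from $q$, evaluate $q$ up to its normalizing constant, and evaluate $\tilde\theta$.
\end{theorem}

The covering hypothesis loses no generality among support constraints, because statistical learnability already implies it.

\begin{theorem}\label{thm:nogap}
Let $\Theta\subseteq\R^d$ be a Borel set and let $n\ge1$. Suppose that some estimator, which may depend on $\Theta$ and have unbounded running time, learns $\nu*\gamma$ from $n$ samples with expected total variation error at most $1/10$ whenever $\nu(\Theta)=1$. Then one algorithm, given only $n$ and $\eps$, achieves both conclusions of Theorem~\ref{thm:cover} with $\eta=0$ for every such $\nu$, in time $\poly(n,d,1/\eps)$.
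\end{theorem}

Here are some priors to which Theorem~\ref{thm:cover} applies.
\begin{enumerate}
\item The prior is supported on $k$ balls of radius $O(\sqrt{\log(dk)})$. The time is $\poly(d,k,1/\eps)$. This includes finite mixtures and the continuous mixtures of \cite{GKL}.
\item The prior is supported on the image of $[0,1]^m$ under an unknown $A$-Lipschitz map, with $A\ge1$. We may take $k=\lceil A\rceil^m$ and $R=\sqrt m$, so the time is $\poly(d,(2A)^m,1/\eps)$. For constant $A$ this is polynomial up to intrinsic dimension $m=O(\log d)$.
\item Each location is a combination of at most $s$ out of $M$ unknown unit vectors, with coefficients in $[-A,A]$ and $A\ge1$. We may take $R=1$ and $k=(3MAs)^s$. For fixed $s$ the time is polynomial, with no incoherence or independence assumption.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\zeta=c\,\eps^2/d^4$ for a small absolute constant $c>0$, and let $\alpha=\zeta/k$. Let $\nu_0$ be the restriction of $\nu$ to the union of those of the $k$ balls that have mass at least $\alpha$. Its mass is $w\ge1-\eta-\zeta$. Run Theorem~\ref{thm:adv} with $\delta=\zeta$. Then apply Theorem~\ref{thm:local} to the resulting list, with radius $11\max\{R,\sqrt{\log(2/\alpha)}\}$ and accuracy $\zeta$. The time is as claimed. With probability at least $1-2\zeta$, the function $p=\nu_0*\gamma$ satisfies $\int p^2/q\le w+\zeta$.

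For the first conclusion, note that
\[
\int\frac{(p-q)^2}{q}\le(w+\zeta)-2w+1\le\eta+2\zeta.
\]
Since $p\le P$, we obtain $\TV(P,q)=\int(q-P)_+\le\int|q-p|\le\sqrt{\eta+2\zeta}$.

For the second, let $\eta=0$ and $\rho=\nu_0/w$. Lemma~\ref{lem:decode} applies with $\Lambda=(1-\zeta)^{-2}$. With $\tau=\sqrt\zeta$ and $n=\lceil d/\zeta\rceil$, its bound is $O(\sqrt\zeta)$. Given $(t,Y)$, the output $\hat\theta$ is independent of $\theta$. Hence, under the prior $\rho$,
\begin{equation}\label{risk}
\E\|\hat\theta-\theta\|^2\le\E\big\|\E[\theta\mid t,Y]-\theta\big\|^2+O(\sqrt\zeta).
\end{equation}

To bound the first term, let $\theta^*(x)$ be the posterior mean under $\rho$ at unit variance. Since $\theta^*(X)-\theta=g-\E[g\mid X]$, we have $\E\|\theta^*(X)-\theta\|^4\le48d^2$. The chi-square divergence of $N(0,(1+t)I)$ from $N(0,I)$ is $(1-t^2)^{-d/2}-1=O(d\zeta)$. By the Cauchy--Schwarz inequality,
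\[
\E\|\theta^*(Y)-\theta\|^2\le\mmse(\rho)+O(d^{3/2}\sqrt\zeta).
\]
The first term on the right of \eqref{risk} is no larger than this.

Let $\tilde\theta$ be the projection of $\hat\theta$ onto $\Ball(X,r)$, where $r=\zeta^{-1/4}$. Projection can increase the loss only if $\|g\|>r$, and then the loss is at most $4\|g\|^2$. This adds at most $4\E\|g\|^4/r^2\le12d^2\sqrt\zeta$ to the risk. The part $\nu-\nu_0$ has mass at most $\zeta$ and contributes at most $\zeta(2r^2+2d)$. Finally, $w\,\mmse(\rho)\le\mmse(\nu)$ because $w\rho\le\nu$. So the risk of $\tilde\theta$ under $\nu$ is at most $\mmse(\nu)+O(d^2\sqrt\zeta)$, which suffices when $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogap}]
Put $R=\sqrt{8\log(800n)}$. We show that $\Theta$ does not contain $8n$ points at pairwise distances above $R$. A maximal separated set then covers $\Theta$ with fewer than $8n$ balls of radius $R$. Since $e^{R^2}=(800n)^8$, Theorem~\ref{thm:cover} completes the proof.

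Suppose that such points exist. We use a standard hypercube argument. Group the points into $4n$ pairs, select one point from each pair by independent fair coins, and let $\nu$ be uniform on the selected points. Rounding a sample to the nearest of the $8n$ points returns its location except with probability $8n\,e^{-R^2/8}=1/100$. Let $\hat\nu$ be the image of the estimator's output under this rounding. Then $\E\,\TV(\hat\nu,\nu)\le0.11$.

In each pair, guess that the point with more $\hat\nu$-mass was selected. Each wrong guess contributes at least $1/(4n)$ to $\|\hat\nu-\nu\|_{\ell^1}$. So the expected fraction of wrong guesses is at most $0.22$. However, a given pair produces none of the $n$ samples with probability at least $3/4$, and in that case the guess is wrong with probability $1/2$. The expected fraction is therefore at least $3/8$, a contradiction.
\end{proof}

\section{Conclusions}
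\label{sec:conclusions}

We have studied a distance-based counterpart of the planted model of \cite{AV}, in which arbitrary locations are observed with Gaussian error. Every cluster of weight $\alpha$ can be located to within $O(R+\sqrt{\log(2/\alpha)})$ in time polynomial in $d$ and $1/\alpha$, however the other points are placed. For every support constraint on the prior, density estimation and denoising take time polynomial in the dimension, the inverse accuracy and the sample complexity of density estimation.

The results have limits. The exponents are very large, and the algorithm is not practical as it stands. The variance of the error must be known, and the analysis is in exact arithmetic. The output density is not itself a Gaussian mixture, and we do not claim to optimize the $k$-means objective.

Several questions remain. One is whether the term $\sqrt\eta$ in Theorem~\ref{thm:cover} can be reduced to $O(\eta)$. Another is whether, for every $\nu$, one can efficiently match the expected log-likelihood of the best mixture of $k$ Gaussians. Finally, our algorithm is a long sequence of eigenvalue computations. It would be interesting to obtain the same guarantees from a single convex program, as \cite{AV} did for planted cliques.

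\end{document}
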